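# A probability space with no lifting, and the ℵ₂ bound for Borel liftings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that Haar measure on the Borel sets, or on the Baire sets, of $2^{\omega_3}$ has no lifting. Thus completeness cannot be dropped from the von Neumann–Maharam lifting theorem in any model of set theory. We also prove that if Lebesgue measure has a Borel lifting, then $\mathfrak c\le\aleph_2$. Both cardinal bounds are optimal. The results hold for category as well as measure, and they exclude even bounded linear liftings.

## 1. Introduction

A *lifting* of a probability space $(\Omega,\mathcal S,\mu)$ is a Boolean homomorphism from the measure algebra into $\mathcal S$ that chooses a representative of each class. Every complete probability space has one, by the theorem of von Neumann and Maharam [Ma]. Two basic questions about incomplete spaces have remained open.

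1. Can every probability space have a lifting? The first undecided case under CH is the Baire $\sigma$-algebra of $2^{\omega_3}$. See Fremlin [F, 535Z] and Shelah [S3, Question 7.5].
2. Can Lebesgue measure have a Borel lifting when $\mathfrak c\ge\aleph_3$? See [F, 535Z].

### Previous results

Under CH, Lebesgue measure has a Borel lifting (von Neumann and Stone [NS]). More generally, under CH every probability space whose measure algebra has size at most $\aleph_2$ has a lifting (Mokobodzki [Mo]; see [F, §535]). Carlson, Frankiewicz and Zbierski [CFZ] obtained a Borel lifting in the $\aleph_2$-Cohen model.

The known negative results for measures are consistency results. Shelah [S1] built a model with $\mathfrak c=\aleph_2$ and no Borel lifting. Burke and Shelah [BS] extended this to positive linear liftings. Shelah [S2] also constructed a ccc quotient of a $\sigma$-algebra with no lifting, but that example does not concern measures.

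The positive results have a common source. The algebras involved are *tightly $\sigma$-filtered* in the sense of Koppelberg [K]. In the language of Avilés and Brech [AB], they are built by iterated push-outs of countable algebras, so homomorphisms on them can be constructed step by step. Geschke [G] proved that no complete Boolean algebra of size at least $\aleph_3$ is tightly $\sigma$-filtered. This is why the push-out description of $\mathcal P(\omega)/\mathrm{fin}$ in [AB] stops at $\mathfrak c=\aleph_2$. We show that the liftings themselves cease to exist at the same cardinal.

### New results

Banach spaces are real, and operators are bounded and linear. Let $B_b(K)$ be the space of bounded Borel functions on $K$, with the supremum norm. Let $\mathcal N$ be either the Haar null ideal or the meagre ideal of $2^\kappa$. Write $L^\infty_{\mathcal N}$ for the quotient of $B_b(2^\kappa)$ by the functions that vanish outside a member of $\mathcal N$.

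**Theorem 1.** *Let $\kappa$ be infinite, with $\max(\kappa,\mathfrak c)\ge\aleph_3$. Then the quotient map $B_b(2^\kappa)\to L^\infty_{\mathcal N}$ has no bounded linear right inverse.*

The hypothesis says exactly that the measure algebra, or the category algebra, has size at least $\aleph_3$. A Borel or Baire lifting induces a linear right inverse of norm one. So both questions have negative answers:

* **In ZFC, Haar measure on the Borel or Baire sets of $2^{\omega_3}$ has no lifting.**
* **If $\mathfrak c\ge\aleph_3$, neither the Lebesgue measure algebra nor the category algebra of $[0,1]$ has a Borel lifting.**

For the second statement, use a Borel isomorphism between $2^\omega$ and $[0,1]$ that preserves measure and category.

The positive results above show that these bounds are sharp. Under CH, Haar measure on $2^\kappa$ has a Borel lifting if and only if $\kappa\le\aleph_2$. After adding $\kappa$ Cohen reals to a model of CH, Lebesgue measure has a Borel lifting if and only if $\kappa\le\aleph_2$.

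The obstruction does not depend on the ideal. Recall that a Banach space $Z$ is *injective* if operators into $Z$ extend from subspaces to arbitrary superspaces.

**Theorem 2.** *The inclusion $C(2^{\omega_3})\to B_b(2^{\omega_3})$ does not factor through an injective Banach space. If $\mathfrak c\ge\aleph_3$, neither does the inclusion $C(2^\omega)\to B_b(2^\omega)$.*

In Section 6 we deduce a ZFC example of a $\sigma$-complete Boolean algebra that is not a quotient of a complete one. Dow and Vermeer [DV] had obtained a consistent example. We also apply Theorem 2 to the algebra of [AB], and answer Problems 2 and 4 of [AB] by a short separate argument.

### Method

A factorization gives a Borel family of finitely additive measures $\mu_p$, indexed by the points of a Cantor cube. We read $\aleph_3$ words from each point $p$ and use test sets that depend on only two words. A free set theorem provides finitely many words for which the measure of each test set can be decided without touching the other words. We then arrange that test sets of very small measure cover a neighbourhood of $p$.

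The free set lemma is due to Hajnal and Máté [HM]. Lemma 8 adapts the avoidance idea of almost disjoint coding [JS] and Kumabe–Slaman forcing [SS]. The search for a finite obstruction was suggested by Fremlin's treatment of liftings that respect coordinates [F, §535] and by the non-repairability examples of Austin and Tao [AT].

## 2. Reduction to one statement

Fix a set $I$ and a family $(A_\xi)_{\xi<\omega_3}$ of subsets of $I$, of one of the following two kinds.

**(a)** $I=\omega$. The $A_\xi$ are infinite and have pairwise finite intersections. Every finite set is disjoint from $\aleph_3$ of them.

**(b)** $I=\omega_3\times\omega$ and $A_\xi=\{\xi\}\times\omega$.

A family of kind (a) exists if $\mathfrak c\ge\aleph_3$. Take any almost disjoint family, and remove $\{0,\dots,n\}$ from $A_{\delta+n}$ for each limit ordinal $\delta$ and $n<\omega$.

**Theorem 3.** *Suppose that an operator $S:C(2^I)\to B_b(2^I)$ satisfies $Sf=f$ whenever $f$ depends only on the coordinates in a single $A_\xi$. Then $S$ does not factor through an injective Banach space.*

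Theorem 2 is a special case.

*Proof of Theorem 1 from Theorem 3.* We use three standard facts.

* $C(K)$ is injective when $K$ is the Stone space of a complete Boolean algebra (Goodner–Nachbin). In particular, $L^\infty_{\mathcal N}$ is injective.
* Each member of $\mathcal N$ lies in a Borel member of $\mathcal N$ that depends on countably many coordinates. For measure this is Kakutani's theorem, and for category it follows from the ccc.
* Each nonempty closed subset of the Cantor set is a retract of it.

Suppose that $\rho$ is a bounded linear right inverse. Let $C\subseteq\kappa$ be countably infinite, with projection $\pi_C:2^\kappa\to2^C$. Since $C(2^C)$ is separable, there is one member of $\mathcal N$ outside which
$$\rho[f\circ\pi_C](x)=f(x|C)\qquad\text{for all }f\in C(2^C).\tag{1}$$
Apply the Fubini or Kuratowski–Ulam theorem, and then the perfect set theorem. We get a countable set $Y\supseteq C$, a point $y\in2^{Y\setminus C}$, and a homeomorphic embedding $s:2^\omega\to2^C$, such that (1) holds whenever $x$ extends $y$ and $x|C\in\operatorname{ran}s$. Choose a continuous $r:2^C\to2^\omega$ with $r\circ s=\mathrm{id}$.

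Suppose first that $\mathfrak c\ge\aleph_3$. Let $\tilde s(p)\in2^\kappa$ extend $s(p)\cup y$ by zeros, and put $\tilde r=r\circ\pi_C$. Then
$$Sf=\rho[f\circ\tilde r]\circ\tilde s\tag{2}$$
defines the inclusion $C(2^\omega)\to B_b(2^\omega)$. It factors through $L^\infty_{\mathcal N}$, contradicting Theorem 3 in case (a).

Now suppose that $\mathfrak c\le\aleph_2$ and $\kappa\ge\aleph_3$. Take disjoint countably infinite sets $C_\xi\subseteq\kappa$ for $\xi<\omega_3$, with data $Y_\xi,y_\xi,s_\xi,r_\xi$ as above. Since $\aleph_2^{\aleph_0}=\aleph_2$, we may pass to $\aleph_3$ indices for which the $Y_\xi$ form a $\Delta$-system. We may also assume that its root misses every $C_\xi$ and that all the $y_\xi$ agree on the root.

For $p=(p_\xi)\in(2^\omega)^{\omega_3}$, let $\tilde s(p)$ extend $\bigcup_\xi(s_\xi(p_\xi)\cup y_\xi)$ by zeros. Put $\tilde r(x)=(r_\xi(x|C_\xi))_\xi$. Both maps are continuous. By (1), the operator (2) fixes every continuous function of a single $p_\xi$. This contradicts Theorem 3 in case (b). ∎

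## 3. Combinatorial lemmas

**Lemma 4** (Hajnal–Máté). *Let $|\Xi|=\aleph_3$, and let $F$ assign a countable set to each two-element subset of $\Xi$. For every $n$, there is an $n$-element subset of $\Xi$ that is free: $\gamma\notin F(\{\alpha,\beta\})$ for all distinct $\alpha,\beta,\gamma$ in it.*

*Proof.* We use induction on $n$, identifying $\Xi$ with $\omega_3$. For $\alpha\ge\omega_1$, put $F'(\alpha)=\bigcup_{\delta<\omega_1}F(\{\delta,\alpha\})$. This set has size at most $\aleph_1$, so $F'(\alpha)\cap\alpha$ is bounded in $\alpha$ when $\operatorname{cf}\alpha=\omega_2$.

Fodor's lemma makes the bound constant on a stationary set. Intersecting with a club, we get $\Xi'\subseteq\omega_3\setminus\omega_1$ of size $\aleph_3$ with $\beta\notin F'(\alpha)$ for all distinct $\alpha,\beta\in\Xi'$. Take a free $n$-element subset of $\Xi'$. Add to it any $\delta<\omega_1$ outside the values of $F$ on its pairs. The result is free. ∎

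### Matched words

Let $\Sigma=\omega^{<\omega}$, ordered by the initial segment relation $\preceq$. We treat the elements of $\Sigma$ as *letters*. For words $x,y\in\Sigma^n$, an *agreement* is a letter $\sigma$ such that $\sigma=x(i)=y(i)$ for some $i<n$.

The pair $(x,y)$ is *matched* if, for all $i\le l<n$,
$$x(i)=y(i)\quad\Longrightarrow\quad x(i)\preceq x(l)\ \text{ or }\ x(i)\preceq y(l).$$
This relation is symmetric and is preserved by truncation. The successive agreements of a matched pair increase under $\preceq$. Let $g(x,y)$ be the last agreement, or the empty sequence if there is none. For a matched pair $(x,y)$ we have:

**(M1)** For every extension $x'$ of $x$, there is an extension $y'$ of $y$ such that $(x',y')$ is matched and $g(x',y')=g(x,y)$. Indeed, choose each new letter of $y'$ to extend $g(x,y)$ and to differ from the corresponding letter of $x'$.

**(M2)** Appending the same letter $\sigma\succeq g(x,y)$ to both words gives a matched pair.

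### Positions

Let $V$ be a finite set with at least five elements. Its two-element subsets are called *edges*. A *channel* is a pair $j=(Q_j,b_j)$, where $Q_j\subseteq V$ has four elements and $b_j\in Q_j$. Let $J$ be the set of channels, and let $\Gamma=\Sigma^J$. This is a countable alphabet. A word $x$ over $\Gamma$ has a component $x^j$ over $\Sigma$ in each channel $j$.

For $W\subseteq V$, a *$W$-position* is a family $(x_v)_{v\in W}$ of finite words over $\Gamma$, all of the same length. For an edge $e=\{u,v\}\subseteq Q_j$, the *test* $(j,e)$ requires that

* $x_u^j=x_v^j$, if $b_j\notin e$;
* $(x_u^j,x_v^j)$ be matched, if $b_j\in e$.

A $W$-position is *legal* if it passes every test $(j,e)$ with $e\subseteq W\cap Q_j$.

Thus, in channel $j$, a legal $V$-position $x$ carries one matched pair. The three vertices of $Q_j\setminus\{b_j\}$ all hold its first word, and $b_j$ holds its second word. Vertices outside $Q_j$ are unconstrained. The agreements of this pair are the *agreements of $x$ in channel $j$*. We write $g_j(x)$ for the value of $g$ on this pair.

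**Lemma 5.** *Let $x$ be a legal $V$-position.*

1. *Let $e$ be an edge and $y$ a legal $e$-position extending $x|e$. There is a legal $V$-position $x'$ extending $x$, with $x'|e=y$, such that $g_k(x')=g_k(x)$ whenever $e\not\subseteq Q_k$.*
2. *If $\sigma\succeq g_k(x)$, some legal extension of $x$ has $\sigma$ as an agreement in channel $k$.*

*Proof.* (1) Work separately in each channel $j$. If $b_j\in e\subseteq Q_j$, then $y$ prescribes both words of the pair, and they are matched. Otherwise $y$ prescribes at most one word of the pair. (When $e\subseteq Q_j\setminus\{b_j\}$, its two prescriptions coincide.) If neither word is prescribed, extend one arbitrarily to the required length. Then use (M1) for the other word. Extend any remaining unconstrained words arbitrarily.

(2) Use (M2) in channel $k$ and (M1) in the other channels. ∎

Now let $x=(x_v)_{v\in V}$ be any family of finite words over $\Gamma$, possibly of different lengths. For an edge $e\subseteq Q_j$, let $m_{j,e}(x)$ be the largest $m\le\min_{v\in e}|x_v|$ such that the two words, truncated to length $m$, pass the test $(j,e)$.

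Let $\Lambda$ be the finite set of quadruples $\lambda=(u,v,j,k)\in V^2\times J^2$ such that
$$u,v\in Q_j,\qquad u\in Q_k,\qquad v\notin Q_k.$$
Put $e(\lambda)=\{u,v\}$ and $k(\lambda)=k$. For $\sigma\in\Sigma$, say that $x$ *hits* $(\lambda,\sigma)$ if
$$m=m_{j,\{u,v\}}(x)\ge1\qquad\text{and}\qquad\sigma\preceq x_u^k(m-1).$$
This property depends only on $x_u$ and $x_v$. For fixed $\lambda$, it cannot hold for two incomparable letters $\sigma$.

**Lemma 6** (covering). *Let $z$ be a legal $V$-position with an agreement $\sigma_k$ in each channel $k$. If $x_v$ extends $z_v$ for at least five vertices $v$, then $x$ hits $(\lambda,\sigma_{k(\lambda)})$ for some $\lambda\in\Lambda$.*

*Proof.* Let $W$ consist of five such vertices, and put
$$m=\min\{m_{j,e}(x):e\subseteq Q_j\subseteq W\}.$$
Then $m$ is at least the length of $z$, which is positive. We claim that there are a channel $j$ with $Q_j\subseteq W$ and distinct $v,u,u'\in Q_j$ such that
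$$m_{j,\{u,v\}}(x)=m_{j,\{u',v\}}(x)=m.\tag{3}$$

If $|x_v|=m$ for some $v\in W$, take any such channel containing $v$ and any two of its other vertices. Otherwise all five words are longer than $m$. Choose $j$ at which the minimum is attained. The three words $x_w^j$, for $w\in Q_j\setminus\{b_j\}$, share their first $m$ letters.

* If their next letters are not all equal, one of these letters differs from both others. Its vertex serves as $v$ in (3).
* If their next letters are equal, the test that fails at length $m+1$ involves $b_j$. All three tests involving $b_j$ then fail at that length, so we take $v=b_j$.

This proves the claim. Now let $k=(W\setminus\{v\},u')$. The truncations of $x_u^k$ and $x_{u'}^k$ to length $m$ are matched, and $\sigma_k$ is one of their agreements. Hence $\sigma_k\preceq x_u^k(m-1)$ or $\sigma_k\preceq x_{u'}^k(m-1)$. By (3), either $\lambda=(u,v,j,k)$ or $\lambda=(u',v,j,k)$ is as required. ∎

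## 4. Deciding Borel sets

Identify $2^I$ with $\mathcal P(I)$, and let $D$ be the set of finite subsets of $I$. Each $A_\xi$ has a natural order of type $\omega$. For each $\xi$ separately, label the points of $A_\xi$ by letters of $\Gamma$, using every letter infinitely often. For $a\in D$, let $w_\xi(a)$ be the word formed by the labels of $a\cap A_\xi$, read in increasing order.

A *frame* is a pair $\Phi=(X,\mathcal T)$, where $X\subseteq\omega_3$ is finite and $\mathcal T\subseteq(\Gamma^{<\omega})^X$. Its poset $\mathbb P_\Phi$ consists of the pairs $(a,N)$ of disjoint subsets of $I$ such that:

* $a$ is finite and $(w_\xi(a))_{\xi\in X}\in\mathcal T$;
* $N$ is covered by a finite set together with finitely many of the sets $A_\zeta$;
* $N\cap A_\xi$ is finite for every $\xi\in X$.

Put $(a',N')\le(a,N)$ if $a'\supseteq a$, $N'\supseteq N$, and $a'\cap A_\xi$ end-extends $a\cap A_\xi$ for every $\xi\in X$.

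A subset of $\mathbb P_\Phi$ is *open* if it is downward closed. A *run* is a sequence $(a_0,N_0)\ge(a_1,N_1)\ge\cdots$. Its *outcome* is $\bigcup_na_n\in2^I$. Given countably many dense sets, every condition begins a run that meets them all.

**Lemma 7.** *For each frame $\Phi$ and Borel set $B\subseteq2^I$, there are an open set $G_\Phi(B)\subseteq\mathbb P_\Phi$ and a countable family $\mathcal O_\Phi(B)$ of dense open sets with the following property. A run that meets every member of $\mathcal O_\Phi(B)$ has its outcome in $B$ if and only if it meets $G_\Phi(B)$.*

*Proof.* For open $G\subseteq\mathbb P_\Phi$, let $G^\perp$ be the open set of conditions with no extension in $G$. Then $G\cup G^\perp$ is dense, and no run meets both $G$ and $G^\perp$.

Suppose first that $B$ is open. Write $[a,N]=\{p:a\subseteq p\subseteq I\setminus N\}$. Take
$$G=\{(a,N):[a,N]\subseteq B\},\qquad \mathcal O=\{G\cup G^\perp\}.$$
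The outcome $p$ of a run lies in every $[a_n,N_n]$. So $p\in B$ if the run meets $G$.

Conversely, let $p\in B$. Choose a finite $K\subseteq I$ such that every point agreeing with $p$ on $K$ belongs to $B$. For all large $n$ we have $p\cap K\subseteq a_n$. Then $(a_n,N_n\cup(K\setminus p))$ is an extension of $(a_n,N_n)$ in $G$. So the run misses $G^\perp$, and therefore meets $G$.

To pass to a complement, replace $G$ by $G^\perp$ and add $G\cup G^\perp$ to $\mathcal O$. To pass to a countable union, take the union of the sets $G$ and the union of the families $\mathcal O$. ∎

We fix one choice of $G_\Phi(B)$ and $\mathcal O_\Phi(B)$ for every $\Phi$ and $B$.

**Lemma 8** (avoidance). *Let $\Phi=(X,\mathcal T)$ be a frame and let $O\subseteq\mathbb P_\Phi$ be dense open. There is a countable set $\operatorname{supp}O\subseteq\omega_3$ with the following property.*

*Let $Y\subseteq\omega_3$ be finite and disjoint from $X\cup\operatorname{supp}O$. Let $(a,N)\in\mathbb P_\Phi$, with $N\cap A_\zeta$ finite for all $\zeta\in Y$. Then there is $(a',N')\le(a,N)$ in $O$ such that, for all $\zeta\in Y$,*
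$$a'\cap A_\zeta=a\cap A_\zeta\qquad\text{and}\qquad N'\cap A_\zeta\text{ is finite}.$$

*Proof.* We first check that $\mathbb P_\Phi$ is ccc. In case (a) there are only countably many first coordinates, and conditions with the same first coordinate are compatible.

In case (b), attach to $(a,N)$ the finite set $X\cup\{\zeta:(a\cup N)\cap A_\zeta\ne\emptyset\}$. Given uncountably many conditions, pass to an uncountable subfamily for which these sets form a $\Delta$-system. Two of these conditions have first coordinates that agree on $A_\zeta$ for every $\zeta$ in the root. Their coordinatewise union extends both.

Now fix a maximal antichain contained in $O$. It is countable. Let $\operatorname{supp}O$ consist of those $\zeta$ for which $N^*\cap A_\zeta$ is infinite for some $(a^*,N^*)$ in the antichain. By almost disjointness, each member contributes only finitely many $\zeta$.

Given $Y$ and $(a,N)$, the pair
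$$\Bigl(a,\ N\cup\bigcup_{\zeta\in Y}(A_\zeta\setminus a)\Bigr)$$
is a condition, because $Y\cap X=\emptyset$. It has a common extension $(a',N'')$ with some member $(a^*,N^*)$ of the antichain. In particular, $a'\cap A_\zeta=a\cap A_\zeta$ for $\zeta\in Y$.

Put $N'=N\cup N^*$. Then $(a',N')$ extends both $(a,N)$ and $(a^*,N^*)$, so it lies in $O$. For $\zeta\in Y$, the set $N'\cap A_\zeta$ is finite because $\zeta\notin\operatorname{supp}O$. ∎

## 5. Proof of Theorem 3

Suppose that $S$ factors through an injective space. Since $D$ is dense in $2^I$, restriction embeds $C(2^I)$ isometrically in $\ell_\infty(D)$. So $S$ extends to an operator $T:\ell_\infty(D)\to B_b(2^I)$. Put $M=\|T\|\ge1$, and define
$$\mu_p(E)=T(1_E)(p)\qquad(p\in2^I,\ E\subseteq D).$$
These set functions have three properties:

* Each $\mu_p$ is finitely additive and $|\mu_p(E)|\le M$. Hence $\mu_p(E_n)\to0$ for every disjoint sequence $(E_n)$.
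* For every $E\subseteq D$, the function $p\mapsto\mu_p(E)$ is Borel.
* If $U$ is a clopen neighbourhood of $p$ depending only on the coordinates in a single $A_\xi$, then $\mu_p(U\cap D)=1$.

Choose a finite set $V$ with $|V|>8M$. Use Sections 3 and 4 with this $V$, and put $\eta=1/(6|\Lambda|)$.

### Step 1. An almost maximal set

This step compensates for the fact that the $\mu_p$ may be signed. Call a real number $t$ *attainable* if
$$G_\Phi(\{p:\mu_p(E)>t\})\ne\emptyset$$
for some frame $\Phi$ and some $E\subseteq D$. By Lemma 7, every attainable number is less than $M$. Also $0$ is attainable, since $\mu_p(D)=1$ for all $p$. Let $\theta$ be the supremum of the attainable numbers.

Choose $t_0>\theta-\eta$, a frame $\Phi_0=(X_0,\mathcal T_0)$, a set $H\subseteq D$, and a condition
$$q_0=(a_0,N_0)\in G_{\Phi_0}(B_0),\qquad\text{where }B_0=\{p:\mu_p(H)>t_0\}.$$
Write $\mathcal O_\emptyset=\mathcal O_{\Phi_0}(B_0)$.

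Let $\Xi$ be the set of all $\zeta\in\omega_3\setminus X_0$ such that $A_\zeta\cap a_0=\emptyset$, the set $A_\zeta\cap N_0$ is finite, and $\zeta\notin\operatorname{supp}O$ for every $O\in\mathcal O_\emptyset$. Then $|\Xi|=\aleph_3$.

### Step 2. A free set of indices

For $W\subseteq V$ and an injection $\psi:W\to\Xi$, define a frame $\Phi_\psi$ with index set $X_0\cup\psi[W]$. It admits a family of words $(x_\xi)$ exactly when
$$(x_\xi)_{\xi\in X_0}\in\mathcal T_0\quad\text{and}\quad(x_{\psi(v)})_{v\in W}\text{ is a legal $W$-position}.$$
For $W=\emptyset$, this frame is $\Phi_0$.

Suppose that the domain of $\psi$ is an edge $e$. For $\lambda\in\Lambda$ with $e(\lambda)=e$, and for $\sigma\in\Sigma$, put
$$E_\psi(\lambda,\sigma)=\{d\in D:(w_{\psi(v)}(d))_{v\in e}\text{ hits }(\lambda,\sigma)\},$$
$$B_\psi(\lambda,\sigma)=\{p:\mu_p(H\cap E_\psi(\lambda,\sigma))<\eta\}.$$
Let $\mathcal O_\psi$ be the union of the countably many families $\mathcal O_{\Phi_\psi}(B_\psi(\lambda,\sigma))$.

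Let $F(\{\alpha,\beta\})$ be the union of the sets $\operatorname{supp}O$ over all $O\in\mathcal O_\psi$ and all bijections $\psi$ from an edge onto $\{\alpha,\beta\}$. This set is countable. By Lemma 4, there is an injection $\varphi:V\to\Xi$ whose range is free for $F$.

Write $\mathbb P=\mathbb P_{\Phi_\varphi}$. When $e$ is an edge or $e=\emptyset$, write $\mathbb P_e=\mathbb P_{\Phi_{\varphi|e}}$ and $\mathcal O_e=\mathcal O_{\varphi|e}$. Our choices ensure that
$$\varphi[V\setminus e]\cap\operatorname{supp}O=\emptyset\qquad(O\in\mathcal O_e).\tag{4}$$
Taking $\psi=\varphi|e(\lambda)$, abbreviate
$$E(\lambda,\sigma)=E_\psi(\lambda,\sigma),\qquad G(\lambda,\sigma)=G_{\Phi_\psi}(B_\psi(\lambda,\sigma)).$$

Every condition in $\mathbb P$ belongs to each $\mathbb P_e$, and every run in $\mathbb P$ is a run in each $\mathbb P_e$. The definition of $\Xi$ gives $q_0\in\mathbb P$. A condition $q=(a,N)\in\mathbb P$ determines the legal $V$-position $x(q)=(w_{\varphi(v)}(a))_{v\in V}$.

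We will use the following *writing operation*. Let $a$ be finite and disjoint from $N$, and suppose that $N\cap A_{\varphi(v)}$ is finite. We can append any prescribed finite word to $w_{\varphi(v)}(a)$ by adding to $a$ sufficiently late points of $A_{\varphi(v)}$ with the required labels. Such points avoid $N$ and every other $A_\xi$ with $\xi\in X_0\cup\varphi[V]$. So the other words are unchanged.

### Step 3. Meeting the dense sets of one edge

**Claim A.** *Let $q\in\mathbb P$, let $e$ be an edge or $\emptyset$, and let $O\in\mathcal O_e$. There is $q'\le q$ in $\mathbb P$ such that $q'\in O$, and $g_k(x(q'))=g_k(x(q))$ whenever $e\not\subseteq Q_k$.*

*Proof.* By (4), Lemma 8 applies to $q$ in $\mathbb P_e$ with $Y=\varphi[V\setminus e]$. It gives an extension $(a',N')\in O$. The words at vertices outside $e$ are unchanged, and $N'$ meets every $A_{\varphi(v)}$ in a finite set. If $e=\emptyset$, take $q'=(a',N')$.

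Otherwise the words of $a'$ at $e$ form a legal $e$-position extending $x(q)|e$. Complete it to a legal $V$-position by Lemma 5(1). Realize this position by writing at the vertices outside $e$. The resulting condition $q'$ extends $q$ in $\mathbb P$. It also extends $(a',N')$ in $\mathbb P_e$, so $q'\in O$. ∎

### Step 4. Choosing agreements of small measure

**Claim B.** *Let $q\in\mathbb P$ and $k\in J$. There are $q'\le q$ in $\mathbb P$ and an agreement $\sigma$ of $x(q')$ in channel $k$ such that $q'\in G(\lambda,\sigma)$ whenever $k(\lambda)=k$.*

*Proof.* Put $\tau=g_k(x(q))$. By Claim A, there is a run in $\mathbb P$ starting at $q$ along which $g_k$ stays equal to $\tau$, and which meets every member of $\mathcal O_e$ for every edge $e\not\subseteq Q_k$. Let $p$ be its outcome.

For each $\lambda$, the sets $E(\lambda,\tau^\frown n)$, $n<\omega$, are pairwise disjoint. So for large enough $n$, the letter $\sigma=\tau^\frown n$ satisfies
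$$\mu_p(H\cap E(\lambda,\sigma))<\eta\qquad\text{whenever }k(\lambda)=k.$$
For these $\lambda$ we have $e(\lambda)\not\subseteq Q_k$. By Lemma 7, applied in $\mathbb P_{e(\lambda)}$, the run meets $G(\lambda,\sigma)$.

Some term of the run therefore belongs to all of these finitely many open sets. At that term, $g_k$ still equals $\tau$. By Lemma 5(2) and the writing operation, this term has an extension $q'$ in which $\sigma$ is an agreement in channel $k$. ∎

Starting from $q_0$, apply Claim B once for each channel. We get $q^*=(a^*,N^*)\le q_0$ and an agreement $\sigma_k$ of $x(q^*)$ in each channel $k$, such that
$$q^*\in G(\lambda,\sigma_{k(\lambda)})\qquad\text{for all }\lambda\in\Lambda.$$

### Step 5. The contradiction

Put $E_\lambda=E(\lambda,\sigma_{k(\lambda)})$. For $v\in V$, let
$$U_v=\{p:p\cap A_{\varphi(v)}\text{ end-extends }a^*\cap A_{\varphi(v)}\}.$$
This set is clopen and depends only on the coordinates in $A_{\varphi(v)}$. By Lemma 6, any $d\in D$ that lies in at least five of the $U_v$ lies in some $E_\lambda$. Hence, pointwise on $D$,
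$$\sum_{v\in V}1_{U_v\cap D}\ \le\ 4+|V|\sum_{\lambda\in\Lambda}1_{E_\lambda}.\tag{5}$$

Let $\mathcal F$ be the finite algebra of subsets of $D$ generated by $H$, the sets $E_\lambda$, and the sets $U_v\cap D$. Take a run in $\mathbb P$ starting at $q^*$ that meets:

* every member of every $\mathcal O_e$, including $\mathcal O_\emptyset$, as Claim A allows;
* every member of $\mathcal O_{\Phi_\varphi}(\{p:\mu_p(E)>\theta+\eta\})$, for each $E\in\mathcal F$.

Let $p$ be its outcome, and write $\mu=\mu_p$. Then $p$ belongs to every $U_v$, so $\mu(U_v\cap D)=1$. By Lemma 7 and the choice of $q_0$ and $q^*$,
$$\mu(H)>\theta-\eta,\qquad \mu(H\cap E_\lambda)<\eta\quad(\lambda\in\Lambda).$$
Since $\theta+\eta$ is not attainable, Lemma 7 also gives $\mu(E)\le\theta+\eta$ for every $E\in\mathcal F$.

Let $\nu$ be the positive part of $\mu|\mathcal F$, that is,
$$\nu(E)=\max\{\mu(E'):E'\in\mathcal F,\ E'\subseteq E\}.$$
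This is a positive measure on $\mathcal F$. It satisfies $\nu(D)\le\min(M,\theta+\eta)$ and $\nu(U_v\cap D)\ge1$. Moreover,
$$\nu(E_\lambda)=\nu(D)-\nu(D\setminus E_\lambda)\le\theta+\eta-\mu(H\setminus E_\lambda)<3\eta.$$
Integrating (5) against $\nu$ gives
$$|V|\le4M+3\eta|\Lambda|\,|V|=4M+\tfrac12|V|.$$
This contradicts $|V|>8M$. Theorem 3 is proved, and with it Theorems 1 and 2. ∎

## 6. Further consequences

**Corollary 9.** *The Baire $\sigma$-algebra of $2^{\omega_3}$ is not a quotient of a complete Boolean algebra. Its Stone space is therefore basically disconnected, but embeds in no compact extremally disconnected space. If $\mathfrak c\ge\aleph_3$, the same holds for the Borel algebra of $2^\omega$.*

*Proof.* Suppose that the algebra is a quotient of a complete algebra $\mathbb A$. The clopen algebra of the cube $2^I$ is free, so its inclusion into the quotient lifts to a homomorphism into $\mathbb A$. Extend both homomorphisms to uniform limits of simple functions. This factors the inclusion $C(2^I)\to B_b(2^I)$ through the injective space $C(\operatorname{St}\mathbb A)$, contradicting Theorem 2. ∎

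For regular $\mathfrak c$, let $\mathfrak B$, $\mathfrak K=\operatorname{St}\mathfrak B$ and $\mathfrak X$ be the Boolean algebra, compact space and Banach space constructed in [AB]. A Banach space is *universally separably injective* if operators into it extend from separable subspaces to arbitrary superspaces. Under CH and in the $\aleph_2$-Cohen model, $C(\mathfrak K)=\ell_\infty/c_0$ has this property.

**Corollary 10.** *If $\mathfrak c\ge\aleph_3$, then $B_b(2^\omega)$ is not universally separably injective. If $\mathfrak c$ is also regular, neither is $C(\mathfrak K)$.*

*Proof.* An operator from $C(2^\omega)$ into a universally separably injective space factors through $\ell_\infty$. By Theorem 2, it suffices to factor the inclusion $C(2^\omega)\to B_b(2^\omega)$ through each of the two spaces. For the first space this is trivial.

For the second, embed $\operatorname{Clop}(2^\omega)$ in $\mathfrak B$. By the additive $\sigma$-skeleton of [AB, Lemma 9], $\mathfrak B$ is reached from a countable algebra containing this copy by a continuous chain of push-outs of countable extensions. A homomorphism into a $\sigma$-complete algebra extends from a countable algebra to any countable superalgebra, by Sikorski's one-step argument. It therefore extends across each of these push-outs. So the inclusion of the clopen sets into the Borel sets extends to $\mathfrak B$, which gives the required factorization. ∎

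For $\mathfrak X$, a direct argument works already at $\aleph_2$. It answers Problems 2 and 4 of [AB] negatively. Avilés and Koszmider [AK] had excluded $\ell_\infty$ under the hypothesis that $\mathcal P(\omega)/\mathrm{fin}$ has an $\omega_2$-chain, which fails in the Cohen model.

**Proposition 11.** *A tightly $\sigma$-filtered Banach space contains no isomorphic copy of $\ell_2(\omega_2)$ or $c_0(\omega_2)$. If CH fails, it contains no isomorphic copy of $\ell_\infty$.*

*Proof.* Let $Y$ be a separable subspace and let $Z$ be a $3\delta$-separated subset of size $\aleph_2$, where $\delta>0$. A subspace of density at most $\aleph_1$ is at distance less than $\delta$ from at most $\aleph_1$ points of $Z$.

In an additive $\sigma$-skeleton [AB, Lemma 20], we can therefore choose a continuous increasing chain $(Y_\alpha)_{\alpha<\omega_2}$ of subspaces of density at most $\aleph_1$, with $Y\subseteq Y_0$, and points $z_\alpha\in Z\cap Y_{\alpha+1}$ with $d(z_\alpha,Y_\alpha)\ge\delta$.

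The space $Y_\alpha+\mathbb Rz_\alpha$ is a push-out of $Y_\alpha$ and a separable space containing $z_\alpha$, over some separable $R_\alpha\subseteq Y_\alpha$. The formula for the push-out norm gives
$$\|y+z_\alpha\|\ge d(y,R_\alpha)+\delta\qquad(y\in Y_\alpha).$$
Fodor's lemma, applied at cofinality $\omega_1$, gives $\beta<\alpha_1<\alpha_2<\cdots$ with every $R_{\alpha_n}\subseteq Y_\beta$. Then $d(y+z_{\alpha_n},Y_\beta)\ge d(y,Y_\beta)+\delta$ for $y\in Y_{\alpha_n}$. By induction,
$$d(z_{\alpha_1}+\dots+z_{\alpha_n},Y)\ge n\delta.$$

This is impossible when $Z$ is the image of the unit vector basis of $\ell_2(\omega_2)$ or $c_0(\omega_2)$. For a copy of $\ell_\infty$, take $Y$ to be the image of $c_0$, and $Z$ the image of the indicators of $\aleph_2$ almost disjoint sets. The displayed distances are then bounded, which is again a contradiction. ∎

Theorem 1 leaves $\mathfrak c=\aleph_2$ as the only value of the continuum that does not decide the existence of a Borel lifting. We do not settle whether PFA excludes one [DH, Question 5.3].
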